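\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\on}{\operatorname}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\VV}{\mathbb V}
\newcommand{\WW}{\mathbb W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\D}{\mathrm D}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Ran}{\mathrm{Ran}}
\newcommand{\spec}{\mathrm{spec}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Whit}{\mathrm{Whit}}
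\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Rep}{\on{Rep}}
\newcommand{\QCoh}{\on{QCoh}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\RHom}{\on{RHom}}
\newcommand{\RG}{\on{R\Gamma}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\Spec}{\on{Spec}}

\newtheorem{Lm}{Lemma}
\newtheorem{Th}{Theorem}
\newtheorem{Pp}{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}
\theoremstyle{definition}
\newtheorem{Def}{Definition}

\begin{document}

\title{Langlands functoriality as a theta correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

We show that geometric Langlands functoriality is a theta lifting for \emph{every} homomorphism $\gamma:\check H\to\check G$, when $H$ and $G$ are products of the groups $\GL_n$, $\SO_{2n}$, $E_8$ and their Levi subgroups. This covers all symmetric powers, exterior powers and tensor products. The role of the Weil representation is played by a vertex algebra
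\begin{equation}\label{Wgamma}
\WW_\gamma=\bigoplus_{\lambda,\mu}\Hom_{\check H}(V^\mu,V^\lambda)\otimes\VV_{H,-}((V^\lambda)^*)\otimes\VV_{G,+}(V^\mu).
\end{equation}
Here $V^\lambda$ and $V^\mu$ run through the irreducible representations of $\check H\simeq H$ and $\check G\simeq G$, and $\VV_\pm$ denotes a Weyl module at the critical level shifted by $\pm1$. On any smooth projective complex curve $X$, the derived sheaf of coinvariants of $\WW_\gamma$ is a $D$-module on $\Bun_H\times\Bun_G$. It is the kernel of a functor $F_\gamma$.

We prove four statements.
\begin{itemize}
\item The simple integrable conformal extensions of the two affine algebras at these levels, which we call Weil algebras, are classified by the reductive subgroups $K\subset\check H\times\check G$. The graph of $\gamma$ gives (\ref{Wgamma}) (Theorem~\ref{Th1}).
\item The Whittaker functor agrees, up to a line bundle on the stack $\Loc_{\check G}$ of local systems, with a functor $\theta_G$ of twisted coherent cohomology on $\Bun_G$. This holds over all of $\Loc_{\check G}$, including the reducible locus (Theorem~\ref{Th2}).
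\item If the Langlands equivalence is normalized by $\theta$, the lifting attached to $K$ is pull-push through $\Loc_K$. In particular, $F_\gamma$ is the direct image along $\bar\gamma:\Loc_{\check H}\to\Loc_{\check G}$ (Theorem~\ref{Th3}, the main result).
\item For $\GL_n\subset\GL_{n+1}$ the algebra $\WW_\gamma$ is the chiral Weil representation of this dual pair, tensored with one pair of free fermions (Theorem~\ref{Th4}).
\end{itemize}

The question comes from the work of V.~Lafforgue and Lysenko \cite{LL}. They showed that theta lifting preserves the Whittaker functor for three families of dual pairs. Together with the Hecke compatibility of \cite{Ly}, this led them to expect that it is the functor $\bar\gamma_*$. The Langlands equivalence is now a theorem \cite{GLC}, so a functoriality functor exists for each $\gamma$, but it is defined by passing through two global equivalences. A theta lifting gives more, namely a kernel of local origin which is the same for all curves.

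Relative Langlands duality \cite{BZSV} predicts such kernels when branching from $\check G$ to $\check H$ is multiplicity free. This fails already for $\Sym^2:\GL_2\to\GL_3$. Recent results in that setting include the local theorem of Mezer \cite{Me} for orthosymplectic pairs and the global theorem of Chen and Wang \cite{CW} for the Gross--Prasad period. Our construction imposes no condition on $\gamma$.

Several of the ideas we use are due to others. For trivial $H$, the sum (\ref{Wgamma}) is a variant of the chiral Hecke algebra of Beilinson and Drinfeld. At our level it was proposed by Creutzig and Gaiotto \cite{CG} as a source of Hecke eigensheaves. Theorem~\ref{Th2} is suggested by the relation $(ST)^3=1$ in the work of Frenkel and Gaiotto \cite{FGa}, who also mention functoriality as a problem for the future. Gaiotto \cite{Gai} uses vertex algebras to build intertwining kernels in genus zero, and conformal embeddings into Weyl algebras are studied in \cite{AKMPP}. The pointwise semisimplicity in Lemma~\ref{Lm1} can also be obtained from \cite{CDR}. We give a direct proof.

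Our results concern unramified $D$-modules. The groups $H$ and $G$ are simply laced, so $\Sp_{2n}$ is not covered, although $K$ may be of any type and disconnected. We expect the line bundle of Theorem~\ref{Th2} to be the inverse of the theta bundle, but we neither prove nor use this.

{\scshape Notation.} The ground field is $\CC$. The curve $X$ is connected of genus $g$, with a fixed square root $\Omega^{1/2}$ of its canonical bundle. Categories are DG categories over super vector spaces, and all functors are derived. Vertex algebras and line bundles are super, and we omit parities and constant lines. No lower bound is imposed on conformal weights. We write $\D(S)$ for the category of left $D$-modules on $S$, and $\D(S)_*$ for the full subcategory of $*$-extensions from quasi-compact open substacks. De Rham direct images are the continuous ones of \cite{DG}. For factorization categories we follow \cite{GLC2}.

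The stack $\Loc_{\check G}$ is derived and quasi-smooth. The tautological functor
$$
\Delta^{\spec}:\Rep(\check G)_{\Ran}\to\QCoh(\Loc_{\check G})
$$
has a fully faithful right adjoint, and the Hecke action $\star$ on $\D(\Bun_G)$ factors through it \cite{Ga,GLC}. The main theorem of \cite{GLC} gives a $\QCoh(\Loc_{\check G})$-linear equivalence
$$
\alpha_G:\D(\Bun_G)\simeq\on{IndCoh}_{\mathrm{Nilp}}(\Loc_{\check G}).
$$
The compact objects on the right are coherent \cite{AG}. Let $\Xi$ be the embedding of $\QCoh(\Loc_{\check G})$ into this category and $\Psi$ its right adjoint. Up to a shift, $\Whit_G=\RG\circ\Psi\circ\alpha_G$.

\section{Theta functors}

\subsection{Admissible groups}

\begin{Def}
An \emph{admissible group} is a Levi subgroup $G$ of a product of groups $\GL_n$, $\SO_{2n}$ and $E_8$. It inherits from these factors an invariant form $b$ on $\fg$ and a line bundle $\Theta$ on $\Bun_G$, defined as follows.
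\begin{itemize}
\item For $\GL_n$, $b(x,y)=\on{tr}(xy)$ and $\Theta_E=\det\RG(X,E\otimes\Omega^{1/2})^{-1}$.
\item For $\SO_{2n}$, take one half of this form and the Pfaffian square root of this line bundle.
\item For $E_8$, take the normalized form and the ample generator of the Picard group.
\end{itemize}
\end{Def}

The form $b$ identifies the coweight lattice with the weight lattice and the coroots with the roots. We use it to identify $\check G$ with $G$, and write $(\lambda,\mu)=b(\lambda,\mu)$ and $|\lambda|^2=(\lambda,\lambda)$. Every root has $|\alpha|^2=2$.

Let $\kappa_c$ be the critical level, that is, minus one half of the Killing form. Let $\omega^{1/2}$ be the Pfaffian square root of the canonical bundle of $\Bun_G$. Put
$$
\kappa_\pm=\kappa_c\pm b,\qquad \cL_\pm=\omega^{1/2}\otimes\Theta^{\pm1}.
$$
The bundle $\cL_\pm$ comes from a factorizable super central extension of the loop group, of level $\kappa_\pm$ and split over $G[[t]]$ (\cite{BD1}, \S4; see also \cite{Zh}). We use this extension to identify $\kappa_\pm$-twisted and ordinary $D$-modules, both on $\Bun_G$ and on the Hecke stacks.

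Let $P_{G,\pm}\in\D(\Bun_G)$ be the $D$-module induced from $\cL_\pm^{-1}$. Define
$$
\theta_G(\cF)=\RHom(P_{G,+},\cF)=\RG(\Bun_G,\cF\otimes\cL_+),
$$
where the cohomology is that of the underlying $\cO$-module. Let $d_G=\dim\Bun_G$. Since $\cL_+\otimes\cL_-=\omega$, for $\cF\in\D(\Bun_G)_*$ we have
\begin{equation}\label{pairing}
\RG_{\mathrm{dR}}(\Bun_G,P_{G,-}\otimes\cF)[-d_G]\simeq\theta_G(\cF).
\end{equation}
Here and below the integral is taken over any quasi-compact open substack from which $\cF$ is extended.

\subsection{Localization}

Let $\KL_\pm$ be the category of $G[[t]]$-integrable $\hat\fg$-modules of level $\kappa_\pm$. It is compactly generated by the Weyl modules $\VV_\pm(V)$ induced from finite-dimensional representations $V$ of $G$. It extends to a unital factorization category whose unit is the vacuum module $\VV_\pm$. The spherical Hecke category acts on it by convolution.

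Let $S_V$ be the Satake sheaf of $V\in\Rep(\check G)$. Thus $S_{V^\lambda}$ is the IC sheaf of $\overline{\Gr}{}^\lambda$, placed in parity $(2\rho,\lambda)$. Let $S_V^\vee$ be its pull-back by inversion. Both are monoidal factorization functors of $V$. We obtain unital factorization functors
$$
\Phi_\pm:\Rep(\check G)\to\KL_\pm,\qquad \Phi_-(V)=S_V*\VV_-,\qquad\Phi_+(V)=S_V^\vee*\VV_+.
$$
They are defined on any smooth curve with a theta characteristic, and are equivariant under changes of the local coordinate. Our convention is that $\star$ is the action of $S_V^\vee$ on $\D(\Bun_G)$. The other convention changes $\alpha_G$ by the Chevalley involution. The action of $S_V$ is denoted $\star^t$.

We need the following results on $\KL_\pm$ and on the localization functor $\Delta_\pm:\KL_{\pm,\Ran}\to\D(\Bun_G)$.
\begin{itemize}
\item[(L1)] Semi-infinite cohomology gives a pairing of $\KL_-$ with $\KL_+$ such that $\langle\VV_-(V^*),M\rangle=\RHom(\VV_+(V),M)$ and $\langle M',S_V^\vee*M\rangle=\langle S_V*M',M\rangle$ (\cite{FG2}, \S22; \cite{GLC2}, \S2).
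\item[(L2)] Localization takes the vacuum module to $P_{G,\pm}$ and commutes with spherical convolution, in families over the Ran space (\cite{GLC2}, \S10). Hence for $\cV\in\Rep(\check G)_{\Ran}$
$$
\Delta_+\Phi_+(\cV)\simeq\cV\star P_{G,+},\qquad\Delta_-\Phi_-(\cV)\simeq\cV\star^tP_{G,-}.
$$
\item[(L3)] For a quasi-compact open substack $j:U\to\Bun_G$, the functor $j^*\Delta_\pm$ has a fully faithful right adjoint (\cite{GLC2}, \S13; see also \cite{Ga}, Proposition~10.1.6).
\end{itemize}

\subsection{Weil algebras}

Let $H$ and $G$ be admissible and put $J=H\times G$. Give $J$ the level $\kappa_-$ on $H$ and $\kappa_+$ on $G$. Write $\KL$, $\VV$, $\Delta$ and $\Phi=\Phi_-\otimes\Phi_+$ for the corresponding objects. The level is noncritical, so the Sugawara operators $L_n$ are defined. On the top of $\VV_\pm(V^\lambda)$ we have
\begin{equation}\label{weight}
L_0=\pm\tfrac12(\lambda,\lambda+2\rho)\in\tfrac12\ZZ.
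\end{equation}

\begin{Def}
A \emph{Weil algebra} for $(H,G)$ is a simple vertex algebra $\WW$ of countable dimension with a homomorphism $\VV\to\WW$, such that the action of the nonnegative modes of the currents integrates to $J[[t]]$, and the translation operator of $\WW$ is the Sugawara operator $L_{-1}$.
\end{Def}

A Weil algebra is conformal. It therefore defines a factorization algebra in $\KL$ on $X$, and so an object $\WW_{\Ran}\in\KL_{\Ran}$.

\begin{Def}
The \emph{theta kernel} of $\WW$ is its derived sheaf of coinvariants
$$
\cT_\WW=\Delta(\WW_{\Ran})\in\D(\Bun_H\times\Bun_G).
$$
The \emph{theta functor} $F_\WW:\D(\Bun_H)_*\to\D(\Bun_G)$ is
$$
F_\WW(\cF)=\pr_{G*}(\cT_\WW\otimes\pr_H^!\cF)[-d_H].
$$
\end{Def}

Neither definition refers to the Langlands equivalence.

\section{Main statements}

\subsection{From subgroups to Weil algebras}

\begin{Th}\label{Th1}
Isomorphism classes of Weil algebras for $(H,G)$ are in bijection with conjugacy classes of reductive, possibly disconnected, subgroups $K\subset\check J$. The algebra attached to $K$ is
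$$
\WW_K=\Phi(\cO(\check J/K))\simeq\bigoplus_V\VV(V)\otimes(V^*)^K,
$$
where $V$ runs through the irreducible representations of $\check J$.
\end{Th}

When $K$ is the graph of $\gamma$ we write $\WW_\gamma$ and $F_\gamma$ for $\WW_K$ and $F_{\WW_K}$. The theorem will be deduced from the next proposition.

\begin{Pp}\label{Pp1}
For admissible $G$, the functors $\Phi_\pm$ are equivalences of unital factorization categories. At a point of $X$ they send $V$ to $\VV_\pm(V)$.
\end{Pp}

We begin with two lemmas at a fixed point. The first is proved by a determinant computation in the style of Jantzen.

\begin{Lm}\label{Lm1}
The modules $\VV_\pm(V^\lambda)$ are irreducible, and
$$
\RHom(\VV_\pm(V),\VV_\pm(V'))=\Hom_G(V,V').
$$
\end{Lm}

\begin{proof}
Fock modules of nonzero level are irreducible, so for the first claim we may assume that $\fg$ is simple. Let $M$ be the Weyl module induced from $V^\lambda$ at the level $\kappa_c+sb$, with $s$ variable. Put $\fu=t^{-1}\fg[t^{-1}]$. Give $V^\lambda$ energy $0$ and $\fg t^{-n}$ energy $n$. The $\fu$-module $M$ is free and independent of $s$. So the Chevalley complex $(\Lambda^\bullet\fu\otimes M,\partial)$ is independent of $s$ and exact in positive energy. Equip it with the product of the standard form on $\Lambda^\bullet\fu$ and the contravariant form of $M$.

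Fix $N>0$ and a dominant weight $\mu$. Let $C_p\subset\Lambda^p\fu\otimes M$ be the space of $\fg$-highest vectors of weight $\mu$ and energy $N$. Its Gram determinant $D_p(s)$ is a polynomial in $s$. If $s$ is a large integer, then $M$ agrees with its integrable quotient in energies $\le N$, and the forms are nondegenerate. By Kostant's formula for the Laplacian (\cite{Ku}, \S3.4), $\partial\partial^*+\partial^*\partial$ then acts on $C_\bullet$ by
$$
c(s)=sN+\tfrac12\bigl(|\lambda+\rho|^2-|\mu+\rho|^2\bigr).
$$
Thus $\partial$ maps the orthogonal complement of its kernel onto its image and multiplies the form by $c(s)$. It follows that
\begin{equation}\label{det}
\prod_pD_p(s)^{(-1)^p}=\mathrm{const}\cdot c(s)^e,\qquad e=-\sum_p(-1)^pp\dim C_p,
\end{equation}
with a nonzero constant. This holds for all large integers $s$, hence identically.

Now take $s=\pm1$. We show by induction on $N$ that $D_0(s)\ne0$ for all $\mu$. For $p>0$ the space $C_p$ involves only energies $<N$ of $M$, so $D_p(s)\neq0$. By (\ref{det}) it is enough to check that $c(s)=0$ implies $e=0$.

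If $x$ runs through the weights of $\fu$, written multiplicatively, then
$$
-\sum_p(-1)^pp\,\on{ch}(\Lambda^p\fu)\,\on{ch}(\Sym\fu)=\sum_x\sum_{m\ge1}x^m.
$$
Let $\chi(\nu)$ be the virtual character given by Weyl's formula. We get
$$
e=\sum_{mn=N}\ \sum_\alpha\,[\chi(\lambda+m\alpha):V^\mu],
$$
where $\alpha$ runs through the weights of $\fg$ with multiplicity. A term vanishes unless $|\lambda+\rho+m\alpha|=|\mu+\rho|$. When $c(s)=0$, this equality says that $\alpha$ is a root and
$$
(\lambda+\rho,\alpha)=sn-m.
$$
The involution $(m,n,\alpha)\mapsto(n,m,-s\alpha)$ preserves this condition. It changes the sign of the term, because the reflection in $\alpha$ takes $\lambda+\rho+m\alpha$ to $\lambda+\rho-sn\alpha$. So $e=0$, and $M$ is irreducible.

An irreducible Weyl module is isomorphic to its contragredient. As a representation of $G[[t]]$ it is therefore coinduced from $G$. Hence
$$
\RHom(\VV_\pm(V),\VV_\pm(V'))=\RHom_{G[[t]]}(V,\VV_\pm(V'))=\Hom_G(V,V').\qedhere
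$$
\end{proof}

\begin{Lm}\label{Lm2}
One has $\Phi_\pm(V)\simeq\VV_\pm(V)$.
\end{Lm}

\begin{proof}
Let $V=V^\lambda$. The object $\Phi_-(V)$ is the complex of global sections of $S_V$, regarded as a $\kappa_-$-twisted right $D$-module on $\Gr$. At a negative level this functor is exact \cite{FG1}. By Lemma~\ref{Lm1}, $\Phi_-(V)$ is then a sum of Weyl modules, and it suffices to compute its character.

Let $z$ be the variable on the maximal torus and let $q$ record the energy. Put
$$
Z(z,q)=\prod_{n\ge1}\det(1-q^nz\mid\fg)^{-1},\qquad\delta(z)=\sum_{w\in W}\epsilon(w)z^{w\rho}.
$$
Let $j_\nu$ be the $*$-extension of the canonical right $D$-module on the Iwahori orbit through $t^\nu$. This orbit is an affine space, of dimension $l_\nu$ say. The character of the twisting line at $t^\nu$ is $z^{-\kappa_-(\nu)}q^{\kappa_-(\nu,\nu)/2}$. A normal weight $x$ at $t^\nu$ contributes $(1-x)^{-1}$ to the character of $\Gamma(j_\nu)$. A tangent weight $x$ contributes $x^{-1}(1-x^{-1})^{-1}=-(1-x)^{-1}$. Therefore
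$$
\on{ch}\Gamma(j_\nu)=(-1)^{l_\nu}z^{-\kappa_-(\nu)}q^{\kappa_-(\nu,\nu)/2}Z(zq^{-\nu},q).
$$
Up to a function of $q$, the quotient $\delta/Z$ is a product of Jacobi theta functions indexed by the positive roots. The substitution $z\mapsto zq^{-\nu}$ multiplies it by $(-1)^{(2\rho,\nu)}z^{-\kappa_c(\nu)}q^{\kappa_c(\nu,\nu)/2}$. As $\kappa_--\kappa_c=-b$, we obtain
$$
\on{ch}\Gamma(j_\nu)=(-1)^{l_\nu+(2\rho,\nu)}\,\frac Z\delta\,\sum_w\epsilon(w)z^{\nu+w\rho}q^{(|\rho|^2-|\nu+w\rho|^2)/2}.
$$
The costalk of $S_V$ at $t^\nu$ has Euler characteristic $(-1)^{(2\rho,\nu)}\dim V_\nu$, by \cite{MV} and torus localization. So the coefficient of $j_\nu$ in the class of $S_V$ is $(-1)^{l_\nu+(2\rho,\nu)}\dim V_\nu$. In the last display the exponent of $q$ depends only on the exponent of $z$. Summing over $\nu$ and applying Weyl's character formula gives
$$
\on{ch}\Phi_-(V)=q^{-(\lambda,\lambda+2\rho)/2}\,\on{ch}(V)\,Z.
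$$
This is the character of $\VV_-(V)$.

At the positive level, (L1) and Lemma~\ref{Lm1} give, for finite-dimensional $V'$,
\begin{align*}
\RHom(\VV_+(V'),\Phi_+(V))&=\langle\Phi_-(V'^*),S_V^\vee*\VV_+\rangle\\
&=\langle\Phi_-(V\otimes V'^*),\VV_+\rangle=\Hom_G(V',V).
\end{align*}
Hence $\Phi_+(V)\simeq\VV_+(V)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pp1}]
By the two lemmas, $\Phi_\pm$ is an equivalence at a point. We pass to families as is done for the critical level in \cite{GLC2}, \S6.

Let $S$ be an affine scheme of finite type mapping to $\Ran$. The category $\Rep(\check G)_S$ is generated by compact dualizable objects, and the vacuum module over $S$ is compact. So $\Phi_{\pm,S}$ preserves compactness. Its right adjoint is then continuous and $\QCoh(S)$-linear, and commutes with base change. Over a geometric point of $S$, factorization identifies $\Phi_{\pm,S}$ with an extension of scalars of a tensor product of pointwise functors. Thus the cones of the unit and counit vanish after tensoring with every residue field of $S$. These fields generate $\QCoh(S)$, so the cones vanish.
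\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th1}]
A vertex algebra with an action of coordinate changes is the same as a chiral algebra given universally on curves with a theta characteristic (\cite{BD2}, 0.15; \cite{FBZ}, Chapter~19). Such an algebra in $\KL$ is a $J[[t]]$-integrable vertex algebra $\WW$ with an equivariant homomorphism from $\VV$. Such an algebra in $\Rep(\check J)$ is a vertex algebra $B$ with an algebraic action of $\check J$.

By Proposition~\ref{Pp1}, $\Phi$ identifies the hearts of the two categories over $X$. It preserves the unit. It also identifies chiral operations, since these are morphisms over the powers of $X$. We therefore get an equivalence between the two kinds of algebras, compatible with subalgebras and ideals:
$$
\WW=\bigoplus_V\VV(V)\otimes C_V\quad\longleftrightarrow\quad B=\bigoplus_VV\otimes C_V.
$$

Give an irreducible $V$ the trivial action of $\on{Der}\CC[[t]]$. By Schur's lemma, the resulting action on $\Phi(V)$ differs from the Sugawara action by a character. This character is zero, because $\on{Der}\CC[[t]]$ is perfect. So coordinate changes act on $\WW$ by the Sugawara operators exactly when they act trivially on $B$. In that case the translation operator of $B$ vanishes, its fields are constant, and $B$ is an ordinary commutative superalgebra. Consequently Weil algebras correspond to nonzero commutative $\check J$-superalgebras $B$ of countable dimension with no stable ideals other than $0$ and $B$.

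We recall the standard description of such a $B$. Its odd part generates a stable nil ideal, so $B$ is even. Having countable dimension, $B$ has a $\CC$-point $y$. Let $K$ be the stabilizer of $y$. The orbit map gives an injection $B\to\cO(\check J)^K$. Choose a finitely generated stable subalgebra $B'$ such that the image of $y$ in $\Spec B'$ still has stabilizer $K$. Then $\check J/K$ is dense and open in $\Spec B'$. The ideal of its complement is stable and nonzero, so it generates the unit ideal of $B$. We get maps
$$
\check J/K\to\Spec B\to\check J/K
$$
whose composition is the identity. The first is therefore a closed embedding, and it is an isomorphism because it is injective on functions. Thus $\check J/K$ is affine, and $K$ is reductive by Matsushima's criterion.

Conversely, if $K$ is reductive then $\cO(\check J/K)$ has the required properties, and it determines $K$ up to conjugacy.
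\end{proof}

\subsection{From $\Whit_G$ to $\theta_G$}

\begin{Th}\label{Th2}
For admissible $G$ there is an invertible object $\cE_G\in\QCoh(\Loc_{\check G})$ with $\alpha_G(P_{G,+})\simeq\Xi(\cE_G)$.
\end{Th}

Thus $\cE_G$ is a shifted line bundle on each connected component. The equivalence
$$
\beta_G=\cE_G^{-1}\otimes\alpha_G
$$
is again compatible with Hecke functors, and $\theta_G=\RG\circ\Psi\circ\beta_G$. We call it the \emph{theta normalized} Langlands equivalence.

The proof needs two lemmas. The first adapts the weight argument of Teleman and Woodward \cite{TW}.

\begin{Lm}\label{Lm3}
The object $P_{G,+}$ is compact.
\end{Lm}

\begin{proof}
Let $S\subset\Bun_G$ be the Harder--Narasimhan stratum with dominant rational coweight $\lambda$. We claim that for all but finitely many $S$, the cohomology of $\cF\otimes\cL_+$ with supports in $S$ vanishes for every $\cF\in\D(\Bun_G)$. Granting this, choose a quasi-compact open union of strata $U_0$ containing the exceptions. Then $\theta_G(\cF)=\RG(U_0,\cF\otimes\cL_+)$, which commutes with colimits by \cite{DG}.

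We choose a standard parabolic $Q$, with Levi factor $M$ and nilradical $\fn$, and a dominant central cocharacter $\xi$ of $M$. If $\lambda$ has a nonzero central component, take $Q=G$ and $\xi$ with $(\xi,\lambda)>0$. Otherwise, after discarding finitely many strata, $(\alpha_i,\lambda)$ is large for some simple root $\alpha_i$. Take for $Q$ the corresponding maximal parabolic, and for $\xi$ a fixed positive multiple of the corresponding fundamental coweight of the derived group. In both cases
$$
(\xi,\lambda)>(1-g)(2\rho,\xi),\qquad(\alpha,\lambda)>\max(0,2g-2)\ \text{ for the roots $\alpha$ of $\fn$}.
$$

Let $S_M\subset\Bun_M$ be the corresponding stratum. The second inequality makes $H^1(X,\fn)$ vanish on $S_M$, where we omit the twist by the bundle. So $S$ is the classifying stack over $S_M$ of a unipotent group scheme with Lie algebra $H^0(X,\fn)$. The cocharacter $\xi$ grades all quasi-coherent complexes on $S_M$. Only weight zero contributes to cohomology, and a $D$-module has weight zero.

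Let $\cN$ be the normal bundle of $S$. The cohomology with supports in $S$ has an exhaustive increasing filtration. Up to shifts, its graded pieces are the cohomologies on $S_M$ of
\begin{equation}\label{pieces}
\cF\otimes\cL_+\otimes\det\cN\otimes\Sym^m\cN\otimes\Lambda^pH^0(X,\fn)^*.
\end{equation}
The last two factors have weights $\le0$. By Riemann--Roch, the weights of $\omega^{1/2}$, $\Theta$ and $\det\cN$ are
$$
\sum_{\alpha>0}(\alpha,\xi)(\alpha,\lambda),\qquad-(\xi,\lambda),\qquad-\sum_{\alpha>0}(\alpha,\xi)\bigl((\alpha,\lambda)+g-1\bigr).
$$
Their sum is $(1-g)(2\rho,\xi)-(\xi,\lambda)<0$. So (\ref{pieces}) has only negative weights, which proves the claim.
\end{proof}

\begin{Lm}\label{Lm4}
Let $\cE$ be a coherent complex on a quasi-smooth stack, and let $C$ be the cone of $\cO\to\mathcal End(\cE)$. If the derived fibre of $C$ at a field-valued point $\sigma$ is zero, then $\cE$ is invertible near $\sigma$.
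\end{Lm}

\begin{proof}
Work over the local ring of a smooth chart at a point above $\sigma$. The cohomology modules of $C$ are finitely generated. The Koszul complex on a set of generators of the maximal ideal is a finite extension of shifts of the residue field, so its tensor product with $C$ is zero. Applying Nakayama's lemma to one generator at a time, we find that $C=0$ over the local ring.

Thus $\on{Ext}^*(\cE,\cE)$ is bounded at this point. It is finitely generated over the ring of cohomological operators (\cite{AG}, Theorem~4.1.8). Hence near $\sigma$ the singular support of $\cE$ lies in the zero section, and $\cE$ is perfect (\cite{AG}, Theorem~4.2.6). The endomorphism complex of its fibre is one-dimensional, so the fibre is one-dimensional.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th2}]
By Lemma~\ref{Lm3}, $\cE=\alpha_G(P_{G,+})$ is coherent. Consider
$$
a:\QCoh(\Loc_{\check G})\to\D(\Bun_G),\qquad Q\mapsto Q\star P_{G,+}.
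$$
The source is a rigid monoidal category and $P_{G,+}$ is compact. So the right adjoint $a^R$ is continuous and $\QCoh(\Loc_{\check G})$-linear, and $a^Ra(Q)=Q\otimes\mathcal End(\cE)$.

By (L2), $a\circ\Delta^{\spec}=\Delta_+\circ\Phi_+$. Let $j:U\to\Bun_G$ be a quasi-compact open substack. By (L3) and Proposition~\ref{Pp1}, the right adjoint of $j^*a\Delta^{\spec}$ is fully faithful. So is that of $\Delta^{\spec}$, and therefore $a^Rj_*$ is fully faithful. An object $\cF\in\D(\Bun_G)_*$ is a $*$-extension from every sufficiently large $U$. It follows that the counit
\begin{equation}\label{counit}
aa^R(\cF)\to\cF
\end{equation}
is an isomorphism for all such $\cF$. By the triangle identity, the unit is an isomorphism on $a^R(\cF)$. In the notation of Lemma~\ref{Lm4}, this means that $a^R(\cF)\otimes C=0$.

Let $Z\subset\Loc_{\check G}$ be the complement of the largest open substack on which $\cE$ is invertible. By Lemma~\ref{Lm4}, $C$ has a nonzero fibre at every point of $Z$. So all fibres of $a^R(\cF)$ on $Z$ vanish. Let $e_Z$ be the local cohomology complex of $\cO$ along $Z$. Then $e_Z\otimes a^R(\cF)$ has zero fibres everywhere, and is zero. By (\ref{counit}), $e_Z\star\cF=0$.

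Since $e_Z\star-$ is a colocalization, for every $\cG\in\D(\Bun_G)$ we have
$$
\RHom(e_Z\star\cG,\cF)=\RHom(e_Z\star\cG,e_Z\star\cF)=0.
$$
This holds for all $\cF\in\D(\Bun_G)_*$. So $e_Z\star\cG$ vanishes on every quasi-compact open substack, and is zero. Taking $\cG=\alpha_G^{-1}\Xi(\cO)$ gives $e_Z=0$. Hence $Z$ is empty.
\end{proof}

\subsection{From $H$ to $G$}

\begin{Th}\label{Th3}
Let $H$ and $G$ be admissible, and let $K\subset\check H\times\check G$ be reductive. Write $p:\Loc_K\to\Loc_{\check H}$ and $q:\Loc_K\to\Loc_{\check G}$ for the induced maps. There is an isomorphism of functors on $\D(\Bun_H)_*$
$$
\beta_G\circ F_{\WW_K}\simeq\Xi\circ q_*p^*\circ\Psi\circ\beta_H.
$$
In particular, for every homomorphism $\gamma:\check H\to\check G$,
$$
\beta_G\circ F_\gamma\simeq\Xi\circ\bar\gamma_*\circ\Psi\circ\beta_H\qquad\text{and}\qquad\theta_G\circ F_\gamma\simeq\theta_H.
$$
\end{Th}

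We derive this from a statement about arbitrary localized kernels.

\begin{Pp}\label{Pp2}
Let $\cV\in\Rep(\check J)_{\Ran}$ and $\cF\in\D(\Bun_H)_*$. Put
$$
F_\cV(\cF)=\pr_{G*}(\Delta\Phi(\cV)\otimes\pr_H^!\cF)[-d_H].
$$
Then, functorially in $\cV$ and $\cF$,
$$
\beta_GF_\cV(\cF)\simeq\Xi\,\pr_{\check G*}\bigl(\Delta^{\spec}(\cV)\otimes\pr_{\check H}^*\Psi\beta_H(\cF)\bigr).
$$
\end{Pp}

\begin{proof}
By (L2), $\Delta\Phi(\cV)$ is the result of applying $\cV$ to $P_{H,-}\boxtimes P_{G,+}$, through $\star^t$ on the first factor and $\star$ on the second. The actions $\star^t$ and $\star$ differ by exchanging the two projections of the Hecke stack. On the support of a compact object these projections are proper and representable. So base change and the projection formula move the Hecke functor for $H$ from $P_{H,-}$ to $\cF$. The resulting object is again a $*$-extension, and (\ref{pairing}) applies to it. This gives
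$$
F_\cV(\cF)\simeq(\theta_H\otimes\mathrm{id})\bigl(\cV\star(\cF\boxtimes P_{G,+})\bigr)
$$
for compact $\cV$. Both sides are continuous in $\cV$ by Lemma~\ref{Lm3}, so the isomorphism holds for all $\cV$.

On the right, $\cV$ acts through
$$
\Delta^{\spec}(\cV)\in\QCoh(\Loc_{\check H})\otimes\QCoh(\Loc_{\check G}).
$$
An object $Q_1\boxtimes Q_2$ of this category produces $\theta_H(Q_1\star\cF)\otimes(Q_2\star P_{G,+})$. By Theorem~\ref{Th2} for $H$ and for $G$, its image under $\beta_G$ is naturally
$$
\RG\bigl(\Loc_{\check H},Q_1\otimes\Psi\beta_H(\cF)\bigr)\otimes\Xi(Q_2).
$$
This is the required formula for $Q_1\boxtimes Q_2$. It is natural in $Q_1$ and $Q_2$, so it identifies the two continuous functors on the tensor product.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th3}]
Let $B$ be the commutative factorization algebra in $\Rep(\check J)$ attached to $\cO(\check J/K)$. By Theorem~\ref{Th1}, $\cT_{\WW_K}=\Delta\Phi(B_{\Ran})$.

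The object $\Delta^{\spec}(B_{\Ran})$ is the chiral homology of $B$ twisted by the universal local system. The chiral homology of a commutative algebra is the derived algebra of functions on the horizontal sections of its spectrum (\cite{BD2}, 4.6; see the appendices of \cite{GLC2} for the derived setting). A horizontal section of the twist of $\check J/K$ is a reduction of the local system to $K$. Hence
$$
\Delta^{\spec}(B_{\Ran})\simeq(p,q)_*\cO_{\Loc_K}.
$$
Proposition~\ref{Pp2} and the projection formula give the first assertion. For a graph, $p$ is an isomorphism and $q=\bar\gamma\circ p$. Applying $\RG\circ\Psi$ gives the last assertion.
\end{proof}

\begin{Rem}
For a local system $\sigma$, let $\Aut_\sigma=\alpha^{-1}\Xi(\sigma_*\CC)$ be the Whittaker normalized Hecke eigensheaf. If $\sigma\in\Loc_{\check H}(\CC)$ is irreducible, then $\Aut_\sigma$ is cuspidal \cite{GLC}, and so it lies in $\D(\Bun_H)_*$ (\cite{DG2}, Proposition~1.4.6). Theorem~\ref{Th3} gives
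$$
F_\gamma(\Aut_\sigma)\simeq\Aut_{\gamma(\sigma)}
$$
up to a shift, whether or not $\gamma(\sigma)$ is irreducible. On eigensheaves the change of normalization thus amounts to a shift.
\end{Rem}

\subsection{From $\GL_n$ to $\GL_{n+1}$}

Let $H=\GL_n$ and $G=\GL_{n+1}$, with $n\ge1$. Consider the representations
$$
A=\Hom(\CC^n,\CC^{n+1}),\qquad D=\Hom(\det\CC^n,\det\CC^{n+1}).
$$
Let $\WW$ be the free field algebra generated in weight $\frac12$ by the even space $A\oplus A^*$ and the odd space $D\oplus D^*$. The even generators form the chiral Weyl algebra of the symplectic space of the dual pair.

\begin{Th}\label{Th4}
The algebra $\WW$ is a Weil algebra. It is isomorphic to $\WW_\gamma$ for $\gamma(h)=\on{diag}(h,1)$.
\end{Th}

\begin{proof}
The algebra $\WW$ is simple, and the quadratic currents make it $J[[t]]$-integrable. Their level is the trace form of $D$ minus the trace form of $A$. On $(x,y)\in\mathfrak{gl}_n\oplus\mathfrak{gl}_{n+1}$ it equals
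$$
-(n+1)\on{tr}(x^2)+(\on{tr}x)^2-n\on{tr}(y^2)+(\on{tr}y)^2=\kappa_-(x,x)+\kappa_+(y,y).
$$

Let $T$ be the translation operator. The derivation $T-L_{-1}$ commutes with the currents. It therefore sends each generating representation to singular vectors of the same type and of weight $\frac32$. We show that there are no such vectors.

The central character of a monomial determines its net degrees in $A$ and in $D$. So in weight $\frac32$ the representation $D$ occurs only in $T(D)$ and $D\otimes A\otimes A^*$, with total multiplicity $2$. The representation $A$ occurs only in $T(A)$, $A\otimes D\otimes D^*$ and $\Sym^2A\otimes A^*$, with total multiplicity $4$, or $3$ if $n=1$. These are also the multiplicities of $D$ in $\on{Lie}(J)\otimes D$ and of $A$ in $\on{Lie}(J)\otimes A$. By Lemma~\ref{Lm1}, the Weyl modules $\VV(D)$ and $\VV(A)$ embed in $\WW$. So they contain all these copies, and none of the copies is singular. The same argument applies to $A^*$ and $D^*$. Hence $T=L_{-1}$, and $\WW$ is a Weil algebra.

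By Theorem~\ref{Th1}, $\WW=\Phi(B)$ with $B=\cO(\check J/K)$. By (\ref{weight}), $L_0=\frac12$ on the generators, so $L_0$ is the free field grading. It follows that $A$, $A^*$, $D$ and $D^*$ each occur once in $B$. They generate $B$, because $\Phi$ preserves subalgebras. Thus $\check J/K$ is a closed orbit in the space of quadruples
$$
f:\CC^n\to\CC^{n+1},\qquad f':\CC^{n+1}\to\CC^n,\qquad u\in D,\qquad u'\in D^*.
$$
The representation $\mathfrak{sl}_n$ of $\check H$ does not occur in $B$, since by (\ref{weight}) it would give vectors of weight $-n$. So $f'f$ is scalar on the orbit.

Projection of the product to the invariants is a nondegenerate pairing on $B$, because its radical is a proper stable ideal. By the multiplicity one property above, $\on{tr}(f'f)$ and $uu'$ are nonzero on the orbit. After rescaling the generators, we may assume that
$$
f'f=1,\qquad uu'=1.
$$
These equations define a single orbit. Take for $f$ and $f'$ the standard inclusion and projection. Their stabilizer consists of the pairs $(h,\on{diag}(h,c))$, and such a pair fixes $u$ exactly when $c=1$. So $K$ is conjugate to the graph of $\gamma$.
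\end{proof}

\end{document}
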